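\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Energy-critical NLS at Every Scaling]{The Energy-critical NLS as the Limit of Quantum Many-body Dynamics at Every Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the 3D defocusing quintic NLS from the dynamics of $N$ bosons with three-body interaction $N^{6\beta-2}V(N^\beta\cdot)$, for every $\beta>0$, on both $\T^3$ and $\R^3$. The data are only assumed to be condensed in an $H^1$ state and to have bounded energy per particle. For such data the result was known on $\T^3$ for $\beta<\frac19$ (Chen and Holmer). The critical value $\beta=\frac12$ had been reached on $\R^3$ for $H^6$ condensates whose many-body energy matches the limiting energy (Triay and Visconti). Our potential may be any nonnegative integrable function, and it may have a hard core when $\beta\geq\frac12$. Pair interactions can be added. This gives the cubic-quintic NLS and, in particular, the time-dependent Gross--Pitaevskii equation for hard spheres. The proof replaces higher order energy estimates by a pointwise heat kernel majorant of the wave function.
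\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Lambda$ be $\R^3$ or $\T^3=\R^3/(2\pi\mathbb Z)^3$. The defocusing energy-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:quintic}
i\partial_t\phi=-\Delta\phi+\tfrac12b_0|\phi|^4\phi\quad\text{in }\R\times\Lambda
\end{equation}
is globally well-posed in $H^1$ \cite{CKSTT,IP}. We want to obtain it, for all $H^1$ data, as the large $N$ limit of the evolution $\psi_N(t)=e^{-itH_N}\psi_N(0)$ in $L^2_s(\Lambda^N)$ generated by
\begin{equation}\label{eq:HN}
H_N=-\sum_{j=1}^N\Delta_{j}+\sum_{i<j<k}N^{6\beta-2}V\big(N^\beta(x_i-x_j),N^\beta(x_i-x_k)\big).
\end{equation}
The limit is expressed through the marginals $\gamma_N^{(k)}=\Tr_{k+1,\dots,N}|\psi_N\rangle\langle\psi_N|$. Chen and Holmer \cite{CH} established it on $\T^3$ for smooth compactly supported $V$ and $\beta<\frac19$. We keep their hypotheses on the data and remove the restrictions on $\beta$, on the domain and on the regularity of $V$.

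For $p\in\{1,2\}$, a \emph{$(p+1)$-body potential} is a measurable $V:\R^{3p}\to[0,\infty]$ such that $V(x_1-x_2,\dots,x_1-x_{p+1})$ is symmetric in $x_1,\dots,x_{p+1}$. On $\T^3$, rescaled potentials are periodized. Hamiltonians are defined by their quadratic forms and act in the closure of the form domain. In relative coordinates the kinetic energy of $p+1$ particles is
\[
L_1=-2\Delta_y,\qquad L_2=-(\nabla_y+\nabla_z)^2-\Delta_y-\Delta_z,
\]
and the \emph{scattering energy} of $V$ is, as in \cite{NRT},
\begin{equation}\label{eq:b}
b(V)=\inf_{\sigma\in\dot H^1(\R^{3p})}\Big\{\langle\sigma,L_p\sigma\rangle+\int V|1-\sigma|^2\Big\}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\Lambda=\T^3$ or $\R^3$, and let $\beta>0$. Let $V$ be a three-body potential which is integrable if $\beta<\frac12$, and integrable outside some ball if $\beta\geq\frac12$. Suppose that

\textup{(a)} $\psi_N(0)\in L^2_s(\Lambda^N)$ has norm one;

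\textup{(b)} $\Tr\big|\gamma_N^{(1)}(0)-|\phi_0\rangle\langle\phi_0|\big|\to0$ for some $\phi_0\in H^1(\Lambda)$;

\textup{(c)} $\langle\psi_N(0),H_N\psi_N(0)\rangle\leq C_0N$ with $C_0$ independent of $N$.

\noindent Then for all $T>0$ and $k\geq1$,
\begin{equation}\label{eq:chaos}
\lim_{N\to\infty}\sup_{|t|\leq T}\Tr\Big|\gamma_N^{(k)}(t)-|\phi(t)\rangle\langle\phi(t)|^{\otimes k}\Big|=0,
\end{equation}
where $\phi$ solves \eqref{eq:quintic} with $\phi(0)=\phi_0$ and\footnote{We follow the conventions of \cite{NS,TV}. The factor $\frac12$ in \eqref{eq:quintic} comes from summing over unordered triples, and the full symmetry of $V$ makes $H_N$ act on bosons.}
\[
b_0=\int_{\R^6}V\ \text{ if }\beta<\tfrac12,\qquad b_0=b(V)\ \text{ if }\beta=\tfrac12,\qquad b_0=0\ \text{ if }\beta>\tfrac12 .
\]
\end{theorem}

If $V$ is integrable, the product states $\phi_0^{\otimes N}$ satisfy (a)--(c) for every normalized $\phi_0\in H^1$. For $\beta=\frac12$ they evolve with the coupling $b(V)$, although their energy involves $\int V$.

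Theorem \ref{thm:main} follows from a result which needs no exact scaling law and allows pair interactions.

\begin{definition}\label{def:short}
A sequence $V_{N,p}$ of $(p+1)$-body potentials is \emph{short-range with coupling} $b_p\in[0,\infty)$ if $N^pb(V_{N,p})\to b_p$ and $V_{N,p}$ is a sum $V'_{N,p}+V''_{N,p}$ of two potentials with the following properties.

\textup{(i)} $N^p\int V''_{N,p}\to0$.

\textup{(ii)} $V'_{N,p}(w)=0$ for $|w|>R_N$, where $N^{-1/2}\leq R_N\to0$.

\textup{(iii)} For each large $N$, either $R_N\leq N^{-1/2}\log N$ or $V'_{N,p}\leq N^{-p}R_N^{-3p}|\log R_N|$.
\end{definition}

\begin{theorem}\label{thm:general}
Let $\Lambda=\T^3$ or $\R^3$. Let $V_{N,1}$ and $V_{N,2}$ be short-range with couplings $b_1$ and $b_2$, and put
\begin{equation}\label{eq:HNgen}
H_N=-\sum_{j=1}^N\Delta_j+\sum_{i<j}V_{N,1}(x_i-x_j)+\sum_{i<j<k}V_{N,2}(x_i-x_j,x_i-x_k).
\end{equation}
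Then \textup{(a)--(c)} imply \eqref{eq:chaos}, where $\phi(0)=\phi_0$ and
\begin{equation}\label{eq:NLS}
i\partial_t\phi=-\Delta\phi+\cN(\phi),\qquad\cN(\phi)=b_1|\phi|^2\phi+\tfrac12b_2|\phi|^4\phi .
\end{equation}
\end{theorem}

For hard spheres of diameter $a/N$ we have $b_1=8\pi a$ and $b_2=0$, and \eqref{eq:NLS} is the Gross--Pitaevskii (GP) equation. Ground states in a trap satisfy (a)--(c) by \cite{LS1}. We know of no earlier derivation of the time-dependent equation for hard spheres.

In physical terms, \eqref{eq:chaos} says that a Bose--Einstein condensate survives the many-body evolution. For pair interactions in $\R^3$ this was proved by Erd\H os, Schlein and Yau \cite{ESY1,ESY2,ESY3}. After cutting off the energy, they proved compactness of the marginals, convergence to an infinite GP hierarchy, and uniqueness for that hierarchy. Quantitative methods were developed in \cite{Pi,BOS,BS,BK}. T.~Chen, Hainzl, Pavlovi\'c and Seiringer \cite{CHPS} simplified the uniqueness step with the quantum de Finetti theorem.

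For three-body interactions, T.~Chen and Pavlovi\'c \cite{CP} treated dimensions one and two, where Xie \cite{Xie} later allowed combined interactions. In three dimensions, Hong, Taliaferro and Xie \cite{HTX} proved uniqueness of small solutions of the hierarchy, and \cite{CH} gave the first full derivation. Nam and Salzmann \cite{NS} reached $\beta<\frac16$ for $H^4$ condensates with a bounded excitation energy, and identified $\beta=\frac12$ as the critical value. Nam, Ricaud and Triay \cite{NRT} solved the ground state problem at that value.

The closest earlier result is that of Triay and Visconti \cite{TV}. They treat $\beta=\frac12$ on $\R^3$ and note that their proof adapts to $\beta<\frac12$. They assume that $\phi_0\in H^6$ and that $V$ is compactly supported, bounded below by a positive constant near the origin, and dominated by a radial decreasing $L^{2+\eta}$ function. For convergence they also need the energy per particle to tend to the NLS energy of $\phi_0$. At $\beta=\frac12$ this requires the data to carry the correct short-range correlations, and it excludes product states. Theorem \ref{thm:main} needs none of these assumptions. On the other hand, \cite{NS,TV} give rates of convergence, and we give none.

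We now explain what is needed to reach large $\beta$ under (a)--(c). Put $S_j=(1-\Delta_j)^{1/2}$. The argument of \cite{CH} starts from bounds on $\|S_1\cdots S_k\psi_N\|$. They are obtained by commuting derivatives through the potential, at a cost of $N^\beta$ each. This restricts $\beta$ and is impossible for a hard core. Moreover, these bounds just fail to control the trace of $\psi_N$ on $\{x_1=x_2=x_3\}$.

We never put more than one derivative on $\psi_N$. If $\psi_N$ has energy at most $EN$ in the spectral sense, then
\[
|\psi_N|\leq e^{(\Delta_1+\dots+\Delta_N)/N}\big|e^{H_N/N}\psi_N\big|
\]
for every nonnegative potential. The right side obeys all the mixed Sobolev bounds. It is also smoothed on the scale $N^{-1/2}$, which is the range of the critical three-body interaction. To use this majorant we put the short-range correlations into the test function: we multiply the annihilation operator by a Jastrow factor of small fixed range $\ell$. In the resulting equation of motion the potential is replaced by a smooth one of range $\ell$. All errors can be estimated in absolute value, by weighted inequalities which are strictly subcritical.

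Several ingredients have precedents. Lieb and Seiringer \cite{LS2} used heat kernel bounds to control collisions in ground states; see also \cite{NRT}. Observables corrected by the scattering solution appear in \cite{Pi,BK,TV}, and our corrector is also modeled on the oscillating test functions of Cioranescu and Murat \cite{CM}. The treatment of a hierarchy as a Liouville equation, solved by superposition, is due to Ammari and Nier \cite{AN} and Ammari, Liard and Rouffort \cite{ALR}.

\subsection{Outline of the Paper}

In \S\ref{sec:energy} we construct the majorant and prove the weighted inequalities. In \S\ref{sec:corrector}, the main part of the paper, we derive an approximate equation of motion for the annihilation operator. We use it in \S\ref{sec:compact} to prove compactness, and in \S\ref{sec:conv} to show that every limit point solves the GP hierarchy.

In \S\ref{sec:unique} we prove uniqueness, without the frequency localization hypothesis of \cite{CH}. For the pure quintic equation, uniqueness of weak solutions and its consequence for the hierarchy were recently obtained by Chen, Holmer and Shen \cite{CHS}, and we claim no novelty in that case. We give a short proof which also allows the cubic term. The two theorems are proved in \S\ref{sec:proof}. Appendix \ref{app} reduces general potentials to bounded ones.

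\section{Energy Estimates via the Heat Kernel}\label{sec:energy}

In \S\S\ref{sec:energy}--\ref{sec:conv} the potentials are those of Theorem \ref{thm:general}. By Appendix \ref{app} we may assume that each is bounded and compactly supported, with no uniformity in $N$. We write $H$ for the operator \eqref{eq:HNgen} with the same potentials and any number $n$ of particles. Its domain is $H^2(\Lambda^n)$. All particle numbers lie in $[N/2,N]$, and $N$ is large. Put
\[
\eps=N^{-1/2},\qquad\Pi_E=\one(H\leq EN),\qquad \cE_n(E)=\{\psi\in\Pi_EL^2_s(\Lambda^n):\|\psi\|\leq1\}.
\]
Constants may depend on $E$, on test functions and on the sequences of potentials. They do not depend on $N$, $n$ or the length $\ell$ introduced in \S\ref{sec:corrector}, unless indicated. The symbol $o(1)$ refers to $N\to\infty$ with $\ell$ fixed. Inner products are linear in the second argument.

\begin{theorem}\label{thm:majorant}
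For every $\psi\in\cE_n(E)$ there is $\Theta_\psi\geq0$ such that $\|S_1\cdots S_5\Theta_\psi\|\lesssim1$ and
\begin{equation}\label{eq:majorant}
|\psi(x_1+s_1,\dots,x_5+s_5,x_6,\dots,x_n)|\leq\Theta_\psi(x_1,\dots,x_n)\quad\text{a.e.}
\end{equation}
whenever $|s_1|,\dots,|s_5|\leq\eps$.
\end{theorem}

\begin{proof}
Let $K=-\sum_j\Delta_j$ and $\xi=e^{H/N}\psi$, so that $\|\xi\|\leq e^E$. The potentials are nonnegative, so the Trotter formula gives
\[
|\psi|=|e^{-H/N}\xi|\leq e^{-K/N}|\xi|=:\Theta_0 .
\]
The function $\Theta_0$ is symmetric, and the $S_j^2$ are commuting positive operators with sum $n+K$. Hence
\[
\|S_1\cdots S_5\Theta_0\|^2\leq\frac{(n-5)!}{n!}\langle\Theta_0,(n+K)^5\Theta_0\rangle\lesssim e^{2E}\sup_{\lambda\geq0}(1+\lambda)^5e^{-2\lambda}.
\]
The heat kernel $q_t$ of $\Lambda$ satisfies $q_{1/N}(x+s)\leq Cq_{2/N}(x)$ for $|s|\leq\eps$. On $\R^3$ this follows from $|x+s|^2\geq\frac12|x|^2-|s|^2$, and on $\T^3$ by periodization. So we can take $\Theta_\psi=C^5e^{(\Delta_1+\dots+\Delta_5)/N}\Theta_0$.
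\end{proof}

We will integrate the majorant against the weights
\[
\kappa_a(x)=(\eps+|x|)^{-a}\one(|x|\leq1),\qquad x\in\Lambda.
\]
They satisfy $\kappa_a\kappa_{a'}=\kappa_{a+a'}$ and $N^{-1}\kappa_a\leq\kappa_{a-2}$.

\begin{lemma}\label{lem:schur}
Let $\|S_1\cdots S_5\Theta\|\leq1$, $k\leq5$ and $a_j\in(2,3)$. Then
\begin{align}
\int|u(x_1-x_2)|\,|\Theta|^2&\lesssim\|u\|_{L^1},\label{eq:schur1}\\
\int\prod_{j=2}^k\kappa_{a_j}(x_1-x_j)\,|\Theta|^2&\lesssim1\qquad\text{if }\sum_{j=2}^k(a_j-2)<2,\label{eq:schur2}\\
\int_\Lambda dz\int\prod_{j=1}^k\kappa_{a_j}(z-x_j)\,|\Theta|^2&\lesssim1\qquad\text{if }\sum_{j=1}^k(a_j-2)<3.\label{eq:schur3}
\end{align}
\end{lemma}

\begin{proof}
Let $G\geq0$ be the convolution kernel of $(1-\Delta)^{-1}$. It belongs to $L^q(\Lambda)$ for $\frac13<\frac1q\leq1$. For $Y\geq0$ on $\Lambda^k$, apply the Schur test to $Y^{1/2}S_1^{-2}\cdots S_k^{-2}Y^{1/2}$ with the test function $Y^{1/2}$. This gives
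\[
\int Y|\Theta|^2\leq\|G^{\otimes k}*Y\|_{L^\infty}\|S_1\cdots S_k\Theta\|^2 .
\]
In \eqref{eq:schur1} the convolution is at most $\|G\|_{L^2}^2\|u\|_{L^1}$. In the other two cases it equals
\[
\int G(x_1-z)\prod_{j=2}^k(G*\kappa_{a_j})(x_j-z)\,dz\qquad\text{and}\qquad\int\prod_{j=1}^k(G*\kappa_{a_j})(x_j-z)\,dz .
\]
By Young's inequality, $G*\kappa_a$ is bounded in $L^q$, uniformly in $\eps$, for $\frac{a-2}3<\frac1q\leq1$. In each case the hypothesis says that the lower bounds on the reciprocal exponents add up to less than one. H\"older's inequality therefore applies.
\end{proof}

From now on $\psi\in\cE_n(E)$ is a function of $x_1,\dots,x_n$, and $\chi\in\cE_{n-1}(E)$ is a function of $x_2,\dots,x_n$. We write $y_j=x_1-x_j$. Integrals involving these functions are over $\Lambda^n$ unless indicated.

\begin{corollary}\label{cor:bilinear}
Let $m\leq2$ and $a\leq2.9$, or $m=3$ and $a\leq2.8$, or $m=4$ and $a\leq2.6$. Then
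\[
\int\kappa_a(y_2)\cdots\kappa_a(y_{m+1})\,\Theta_\chi\Theta_\psi\lesssim1 .
\]
\end{corollary}

\begin{proof}
It suffices to take the largest $a$. Write $\kappa_a=\kappa_{a'}^{1/2}\kappa_{a''}^{1/2}$, with $(a',a'')$ equal to $(2.9,2.9)$, $(2.65,2.95)$ and $(2.48,2.72)$ in the three cases. Then $m(a'-2)<2$ and $m(a''-2)<3$. After Cauchy--Schwarz, use \eqref{eq:schur2} for $\Theta_\psi$, and \eqref{eq:schur3} with $z=x_1$ for $\Theta_\chi$.
\end{proof}

\section{The Equation of Motion via a Jastrow Corrector}\label{sec:corrector}

For $h\in C_c^\infty(\Lambda)$ define $a_h:L^2_s(\Lambda^n)\to L^2_s(\Lambda^{n-1})$ by
\[
a_h\psi=\int\overline{h(x_1)}\,\psi\,dx_1,\qquad\text{so that }\|a_h\|\leq\|h\|_{L^2}.
\]
The letters $A,A'$ denote subsets of $\{2,\dots,n\}$ with one or two elements. Given functions $u_p$ on $\R^{3p}$, $p=1,2$, with $u_2(y,z)=u_2(z,y)$, we put $u_A=u_{|A|}((y_j)_{j\in A})$, periodized if $\Lambda=\T^3$. Thus $\sum_AV_A$ is the part of the interaction which involves the first particle.

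Let $\Gamma_p>0$ be the fundamental solution of $L_p$ that is homogeneous of degree $2-3p$. Fix a smooth radial cutoff $0\leq\theta\leq1$ on $\R^{3p}$, equal to $1$ for $|w|\leq\frac12$ and to $0$ for $|w|\geq1$. For $0<\ell\leq\frac18$ put
\[
\theta_\ell=\theta(\cdot/\ell),\qquad\cU_{p,\ell}=L_p\big((1-\theta_\ell)\Gamma_p\big)=\ell^{-3p}\cU_{p,1}(\cdot/\ell).
\]
This function is smooth and supported in $|w|\leq\ell$. It has integral one, since it equals $\delta-L_p(\theta_\ell\Gamma_p)$. Define
\begin{equation}\label{eq:B}
B_{h,\ell}\psi=a_{-\Delta h}\psi+\sum_{p=1,2}\frac{b_p}{N^p}\sum_{|A|=p}\int\overline{h(x_1)}\,\cU_{p,\ell}\big((y_j)_{j\in A}\big)\psi\,dx_1 .
\end{equation}
Clearly $\|B_{h,\ell}\|\leq C_\ell$.

\begin{theorem}\label{thm:motion}
Fix $E$, $h$ and $\ell$, and let $\Pi=\Pi_E$. For $N\geq N_0(E,h,\ell)$ there is an operator $\tilde a_h=\Pi\tilde a_h\Pi$ such that
\begin{equation}\label{eq:motion}
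\|\tilde a_h-\Pi a_h\Pi\|\lesssim\ell^{6/5},\qquad\|\tilde a_hH-H\tilde a_h-\Pi B_{h,\ell}\Pi\|\lesssim\ell^{1/5},\qquad\|\Pi B_{h,\ell}\Pi\|\lesssim\ell^{-1}.
\end{equation}
In particular, for all $t\in\R$,
\begin{equation}\label{eq:equi}
\|\Pi(e^{itH}a_he^{-itH}-a_h)\Pi\|\lesssim\ell^{6/5}+|t|/\ell .
\end{equation}
\end{theorem}

\subsection{The Scattering Solution}

Write $V'_p=V'_{N,p}$, $V''_p=V''_{N,p}$ and $R=R_N$. As $V_p'$ is bounded with compact support, the infimum $b(V'_p)$ has a unique minimizer $\sigma_p$. It satisfies
\[
0\leq\sigma_p\leq1,\qquad L_p\sigma_p=\nu_p:=V'_p(1-\sigma_p),\qquad\sigma_p=\Gamma_p*\nu_p,\qquad\int\nu_p=b(V_p').
\]
These standard facts follow from the Euler--Lagrange equation; see \cite{NRT}. By uniqueness, $\sigma_2(y,z)=\sigma_2(z,y)$. Since $b(V_p')\leq b(V_{N,p})\leq b(V_p')+\int V_p''$, we have $N^p\int\nu_p\to b_p$. Put
\[
\omega_p=\theta_\ell\sigma_p,\qquad U_p=L_p\big((1-\theta_\ell)\sigma_p\big),\qquad g_p=|\nabla\omega_p|+\ell^{-1}\omega_p+\ell|U_p| .
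\]
We have no useful pointwise bound on $g_p$ inside the range of the potential. Because of \eqref{eq:majorant}, it is enough to bound the local average
\[
g_p^\sharp(w)=\Big(\eps^{-3p}\int_{|w'-w|\leq3\eps}g_p(w')^2\,dw'\Big)^{1/2}.
\]

\begin{lemma}\label{lem:scatt}
For fixed $\ell$ and large $N$,
\begin{gather}
(L_p+V_p')(1-\omega_p)=U_p,\qquad\|N^pU_p-b_p\cU_{p,\ell}\|_{L^\infty}=o(1),\label{eq:sc1}\\
N^p\|\omega_p\|_{L^1}\lesssim\ell^2,\qquad N^p\int\big(|\nabla\omega_p|^2+V_p'(1-\omega_p)^2\big)\lesssim1,\label{eq:sc2}\\
N^pg_p^\sharp(w)\lesssim\ell^{1/5}(\eps+|w|)^{-2.6p}\,\one(|w|\leq\tfrac14).\label{eq:sc3}
\end{gather}
\end{lemma}

\begin{proof}
Take $N$ so large that $11R<\ell/2$. Then $\theta_\ell=1$ on the support of $V_p'$, which gives the identity in \eqref{eq:sc1}. Both $U_p$ and $\cU_{p,\ell}$ are supported in $\ell/2\leq|w|\leq\ell$. On this annulus $N^p\Gamma_p*\nu_p\to b_p\Gamma_p$ in $C^2$, because $R\to0$. This proves \eqref{eq:sc1}. The first bound in \eqref{eq:sc2} follows from $\int_{|w|\leq2\ell}\Gamma_p\lesssim\ell^2$. The second follows from $b(V_p')\lesssim N^{-p}$ and Hardy's inequality.

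For $|w|\geq2R$, the formula $\sigma_p=\Gamma_p*\nu_p$ gives $N^pg_p\lesssim|w|^{1-3p}\one(|w|\leq\ell)$. Since $\eps\leq R$, we get $N^pg_p^\sharp\lesssim|w|^{1-3p}\one(|w|\leq2\ell)$ for $|w|\geq8R$. This implies \eqref{eq:sc3} there, because $1-3p+2.6p\geq\frac15$.

For $|w|\leq8R$ it suffices to show that $N^pg_p^\sharp=o(R^{-2.6p})$. Only points $|w'|\leq11R$ contribute, and at these $g_p=|\nabla\sigma_p|+\sigma_p/\ell$. If $R\leq\eps\log N$, we use $\|\nabla\sigma_p\|_{L^2}^2\lesssim N^{-p}$ and $\sigma_p\leq1$ to get
\[
N^pg_p^\sharp\lesssim\eps^{-2.5p}+\eps^{-2p}/\ell=o(R^{-2.6p}).
\]
Otherwise $N^p\nu_p\leq R^{-3p}|\log R|$ by Definition \ref{def:short}. Then $\sigma_p=\Gamma_p*\nu_p$ gives $N^pg_p^\sharp\lesssim R^{1-3p}|\log R|=o(R^{-2.6p})$.
\end{proof}

\subsection{Estimates for the Error Terms}

We first note that
\begin{equation}\label{eq:L1}
\sum_A\int|u_A|\,|\chi|^2\lesssim\sum_{p=1,2}N^p\|u_p\|_{L^1}.
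\end{equation}
Indeed, by symmetry we may take $A=\{2\}$ or $\{2,3\}$. Integrating $|u_A|$ in $x_1$ gives the constant $\|u_1\|_{L^1}$ in the first case. In the second it gives a function of $x_2-x_3$ with $L^1$ norm at most $\|u_2\|_{L^1}$, and \eqref{eq:schur1} applies to $\Theta_\chi$.

\begin{proposition}\label{prop:errors}
For fixed $\ell$ and large $N$, each of the quantities
\begin{align*}
I&=\sum_A\int g_A|\chi||\psi|,&II&=\sum_{A\neq A'}\int g_Ag_{A'}|\chi||\psi|,\\
III&=\sum_{j\geq2}\sum_{A\ni j}\int g_A|\nabla_j\chi||\psi|,&IV&=\sum_A\int V_A''|\chi||\psi|
\end{align*}
is $O(\ell^{1/5})$, uniformly in $\psi\in\cE_n(E)$ and $\chi\in\cE_{n-1}(E)$.
\end{proposition}

\begin{proof}
\emph{Estimates for $I$ and $II$.} By the symmetry of $\chi$ and $\psi$, we may relabel each term so that only $x_1,\dots,x_5$ occur in the weight. Translate these variables by $s_1,\dots,s_5$, apply \eqref{eq:majorant} to $\psi$ and to $\chi$, and average over $|s_j|\leq\eps$. The average of the translates of $g_A^2$ is $O((g_A^\sharp)^2)$. By Cauchy--Schwarz in the shifts,
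\begin{equation}\label{eq:shift}
\int g_A|\chi||\psi|\lesssim\int g_A^\sharp\Theta_\chi\Theta_\psi,\qquad\int g_Ag_{A'}|\chi||\psi|\lesssim\int g_A^\sharp g_{A'}^\sharp\Theta_\chi\Theta_\psi .
\end{equation}
By \eqref{eq:sc3}, for $0\leq a\leq5.2$,
\begin{equation}\label{eq:split}
Ng_1^\sharp(y)\lesssim\ell^{1/5}\kappa_{2.6}(y),\qquad N^2g_2^\sharp(y,z)\lesssim\ell^{1/5}\kappa_a(y)\min\{\kappa_{5.2-a}(z),\kappa_{5.2-a}(z-y)\}.
\end{equation}
Taking $a=2.6$ and using Corollary \ref{cor:bilinear}, we get $I\lesssim\ell^{1/5}$.

In $II$, each type of pair occurs $O(N^{|A\cup A'|})$ times. By \eqref{eq:split}, the function $\ell^{-2/5}N^{|A\cup A'|}g_A^\sharp g_{A'}^\sharp$ is bounded by a constant times
\[
\begin{array}{ll}
\prod_{j\in A\cup A'}\kappa_{2.6}(y_j)&\text{if }A\cap A'=\varnothing,\\[3pt]
N^{-1}\kappa_{4.8}(y_2)\kappa_{2.8}(y_3)\kappa_{2.8}(y_4)&\text{if }A=\{2,3\},\ A'=\{2,4\},\\[3pt]
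N^{-1}\kappa_{4.9}(y_2)\kappa_{2.9}(y_3)&\text{if }A=\{2\},\ A'=\{2,3\}.
\end{array}
\]
Up to relabeling and exchanging $A$ and $A'$, these are all the cases. Since $N^{-1}\kappa_a\leq\kappa_{a-2}$, Corollary \ref{cor:bilinear} covers each of them. Hence $II\lesssim\ell^{2/5}$.

\emph{Estimate for $III$.} We have $\|\nabla_2\chi\|^2\leq2E$. By symmetry and Cauchy--Schwarz in $X=(x_2,\dots,x_n)$, it follows that $III\lesssim\|Z_1\|+\|Z_2\|$, where
\[
Z_1(X)=N\int g_{\{2\}}|\psi|\,dx_1,\qquad Z_2(X)=N\sum_{k\geq3}\int g_{\{2,k\}}|\psi|\,dx_1 .
\]
Write each squared norm as an integral over $x_1,x_1',X$. In $\|Z_2\|^2$ there are at most $N^2$ terms equal to the one with indices $(k,k')=(3,4)$, and at most $N$ equal to the one with $(3,3)$. Average over shifts of $x_1,x_1',x_2,x_3,x_4$ as in \eqref{eq:shift}. Then use \eqref{eq:split} with $a=2.8$ and the second entry of the minimum. This gives
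\[
\|Z_1\|^2+\|Z_2\|^2\lesssim\ell^{2/5}\int Y(X)\Big(\int\kappa_{2.8}(x_2-x_1)\Theta_\psi\,dx_1\Big)^2dX\lesssim\ell^{2/5}\int Y\kappa_{2.8}(x_2-x_1)\Theta_\psi^2,
\]
where
\[
Y=1+\kappa_{2.4}(x_2-x_3)\kappa_{2.4}(x_2-x_4)+N^{-1}\kappa_{4.8}(x_2-x_3).
\]
Apply \eqref{eq:schur2} with $x_2$ as the center. The lists of exponents are $(2.8)$, $(2.8,2.4,2.4)$ and $(2.8,2.8)$, and each has $\sum(a_j-2)\leq1.6$. Hence $III\lesssim\ell^{1/5}$.

\emph{Estimate for $IV$.} By symmetry, $\sum_A\int V_A|\psi|^2\leq\frac3n\langle\psi,H\psi\rangle\leq6E$. Cauchy--Schwarz and \eqref{eq:L1} give $IV^2\lesssim\sum_pN^p\int V_p''=o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:motion}}

Define
\[
F=\prod_A(1-\omega_A),\qquad\tilde a_h\psi=\Pi\int\overline{h(x_1)}\,F\,\Pi\psi\,dx_1 .
\]
Let $F^A$ and $F^{AA'}$ be the products with the indicated factors omitted. All factors lie in $[0,1]$, so $0\leq1-F\leq\sum_A\omega_A\leq\ell\sum_Ag_A$. The estimate for $I$ now gives the first bound in \eqref{eq:motion}.

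For each $N$, the function $F$ is Lipschitz and has a bounded Laplacian. Hence $hF\chi\in H^2(\Lambda^n)$, where $h=h(x_1)$, and
\[
\langle\chi,(\tilde a_hH-H\tilde a_h)\psi\rangle=\langle D,\psi\rangle,\qquad D=H(hF\chi)-hF\,H\chi .
\]
The interactions among $x_2,\dots,x_n$ cancel in $D$. With $\Delta F$ denoting the Laplacian in all variables,
\[
D=(-\Delta h)F\chi-2(\nabla h\cdot\nabla_1F)\chi-2h\sum_{j\geq2}\nabla_jF\cdot\nabla_j\chi+h\chi\Big(-\Delta F+\sum_AV_AF\Big).
\]
By \eqref{eq:sc1} and the product rule,
\[
-\Delta F+\sum_AV_AF=\sum_AU_AF^A+\sum_AV_A''F-\sum_{A\neq A'}F^{AA'}\sum_{j=1}^n\nabla_j\omega_A\cdot\nabla_j\omega_{A'} .
\]
Here $|\nabla_j\omega_A|\lesssim g_A$, and $\nabla_j\omega_A=0$ unless $j\in A\cup\{1\}$. Also $|U_A|(1-F^A)\leq\sum_{A'\neq A}g_Ag_{A'}$. Therefore
\[
\Big|\Big\langle D-\Big(-\Delta h+h\sum_AU_A\Big)\chi,\psi\Big\rangle\Big|\lesssim I+II+III+IV\lesssim\ell^{1/5}.
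\]
By \eqref{eq:sc1}, $\langle(-\Delta h+h\sum_AU_A)\chi,\psi\rangle=\langle\chi,B_{h,\ell}\psi\rangle+o(1)$. This proves the second bound in \eqref{eq:motion}. Together with $|U_A|\leq g_A/\ell$ and the estimate for $I$, it also proves the third. Finally, \eqref{eq:equi} follows by integrating the derivative of $e^{itH}\tilde a_he^{-itH}$. \qed

\section{Compactness at Bounded Energy}\label{sec:compact}

In this section and the next, $\psi_N(0)\in\cE_N(E)$ is normalized. We put
\[
\mathbb B=\{\phi:\|\phi\|_{L^2}\leq1,\ \|\phi\|_{H^1}^2\leq E+2\}.
\]

\begin{theorem}\label{thm:compact}
Let $T>0$. Every subsequence has a further subsequence along which
\[
\Tr J\gamma_N^{(k)}(t)\to\int\langle\phi^{\otimes k},J\phi^{\otimes k}\rangle\,d\mu_t(\phi)\quad\text{uniformly on }[0,T]
\]
for all $k$ and all compact $J$. The $\mu_t$ are phase-invariant Borel probability measures on $\mathbb B$.
\end{theorem}

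We first show that adding or removing a particle hardly changes the energy per particle.

\begin{lemma}\label{lem:window}
If $E<E'$, then $\|(1-\Pi_{E'})a_h\Pi_E\|+\|(1-\Pi_{E'})a_h^*\Pi_E\|=o(1)$.
\end{lemma}

\begin{proof}
Let $E''>E'$. We begin with energies above $E''N$. Since the potentials are nonnegative, $\langle a_h\psi,Ha_h\psi\rangle\leq\|h\|_{L^2}^2\langle\psi,H\psi\rangle$. Hence $\|(1-\Pi_{E''})a_h\Pi_E\|\lesssim(E'')^{-1/2}$.

The vector $a_h^*\chi$ is the projection of $h\chi$ onto the symmetric functions, and this projection commutes with $H$. Put $F_\flat=\min_A(1-\omega_A)$. Then
\[
(1-F_\flat)^2\leq\sum_A\omega_A,\qquad|\nabla F_\flat|^2\leq\sum_A|\nabla\omega_A|^2,\qquad V_AF_\flat^2\leq V_A'(1-\omega_A)^2+V_A'' .
\]
By \eqref{eq:L1} and \eqref{eq:sc2}, we have $\|h(1-F_\flat)\chi\|\lesssim\ell$, and the energy of $hF_\flat\chi$ is $O(N)$. As $\ell$ is arbitrary,
\[
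\limsup_{N\to\infty}\|(1-\Pi_{E''})a_h^*\Pi_E\|\lesssim(E'')^{-1/2}.
\]
The constants so far do not depend on $E''$.

It remains to show that $\|Z\|=o(1)$ for fixed $E''$, where $Z=(\Pi_{E''}-\Pi_{E'})a_h\Pi_E$ or $Z=(\Pi_{E''}-\Pi_{E'})a_h^*\Pi_E$. Choose a Schwartz function $\zeta$ with $\int\zeta=1$ and $\int\zeta(s)e^{is\lambda}ds=0$ for $|\lambda|\geq\frac12(E'-E)$. By the spectral theorem,
\[
\int\zeta(s)\,e^{isH/N}Ze^{-isH/N}\,ds=0 .
\]
So \eqref{eq:equi}, with $E''$ in place of $E$, gives $\|Z\|\leq C_{E''}(\ell^{6/5}+(N\ell)^{-1})$. Let $N\to\infty$ and then $\ell\to0$.
\end{proof}

Iterating the lemma with intermediate energies gives $\|(1-\Pi_{E+1})\mathcal A\Pi_E\|=o(1)$ for every fixed product $\mathcal A$ of operators $a_h$ and $a_h^*$. We use this in the following form.

\medskip
\noindent($*$) \emph{If $\mathcal A_1,\mathcal A_2$ are such products and $\|Z\|$ is bounded in $N$, then inserting $\Pi_{E+1}$ between any factors of $\langle\psi_N(t),\mathcal A_1Z\mathcal A_2\psi_N(t)\rangle$ changes it by $o(1)$, uniformly in $t$.}
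\medskip

Fix an orthonormal basis $\{e_j\}\subset C_c^\infty(\Lambda)$ of $H^{-1}$ whose span is dense in $H^1$. Then $\sum_j|\langle e_j,\phi\rangle|^2=\|\phi\|_{H^1}^2\in[0,\infty]$ for all $\phi\in L^2$.

\begin{proof}[Proof of Theorem \ref{thm:compact}]
For $J=|f_1\otimes\dots\otimes f_k\rangle\langle h_1\otimes\dots\otimes h_k|$ with $f_j,h_j\in C_c^\infty$,
\begin{equation}\label{eq:moment}
M_N(t):=\Tr J\gamma_N^{(k)}(t)=\langle\psi_N(t),a_{f_k}^*\cdots a_{f_1}^*a_{h_1}\cdots a_{h_k}\psi_N(t)\rangle .
\end{equation}
By ($*$) and \eqref{eq:equi}, $|M_N(t)-M_N(s)|\lesssim\ell^{6/5}+|t-s|/\ell+o(1)$ for every $\ell$. Thus the continuous functions $M_N$ are equicontinuous. Countably many such $J$ span a dense set of compact operators. The Arzel\`a--Ascoli theorem and a diagonal argument give a subsequence along which $\gamma_N^{(k)}(t)$ converges weak*, uniformly in $t$, for every $k$.

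The weak quantum de Finetti theorem \cite[Theorem 2.2]{LNR} states that weak* limits of the marginals of normalized bosonic states have the form $\int|\phi\rangle\langle\phi|^{\otimes k}d\mu(\phi)$. Here $\mu$ is a unique phase-invariant Borel probability measure on the unit ball of $L^2$. This defines $\mu_t$.

Let $Q_m(\phi)=\sum_{j\leq m}|\langle e_j,\phi\rangle|^2$. If $\chi=\Pi_{E+1}\chi$ is a symmetric function of $N-k$ particles, then
\[
\sum_j\|a_{e_j}\chi\|^2=\|S_1\chi\|^2\leq(E+2+o(1))\|\chi\|^2 .
\]
Apply this to $\chi=\Pi_{E+1}a_{e_{j_1}}\cdots a_{e_{j_k}}\psi_N(t)$, sum over $j_1,\dots,j_k\leq m$, and use ($*$). We get $\int Q_m^{k+1}d\mu_t\leq(E+2)\int Q_m^kd\mu_t$ for all $k\geq0$. Hence $Q_m\leq E+2$ almost everywhere for every $m$, and $\mu_t(\mathbb B)=1$.
\end{proof}

\section{Convergence to the GP Hierarchy}\label{sec:conv}

Let $\cX(\phi)=-i(-\Delta\phi+\cN(\phi))$. This map from $H^1$ to $H^{-1}$ is continuous, and bounded on bounded sets. The next theorem is the GP hierarchy of \eqref{eq:NLS}, tested against operators of finite rank and written in terms of $\mu_t$.

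\begin{theorem}\label{thm:conv}
Let $\mu_t$ be as in Theorem \ref{thm:compact}. For every polynomial $P$ in finitely many $\langle e_j,\phi\rangle$ and their conjugates,
\begin{equation}\label{eq:liouville}
\int P\,d\mu_t-\int P\,d\mu_0=\int_0^t\int dP(\phi)[\cX(\phi)]\,d\mu_s(\phi)\,ds .
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $P$ is a monomial. By phase invariance both sides vanish unless $P=\prod_{j\leq k}\langle\phi,f_j\rangle\langle h_j,\phi\rangle$. In that case $\int Pd\mu_t$ is the limit of \eqref{eq:moment}.

Apply Theorem \ref{thm:motion} with $\Pi=\Pi_{E+1}$. Let $\tilde M_N$ be \eqref{eq:moment} with each $a$ replaced by $\tilde a$. By ($*$) and \eqref{eq:motion}, $\tilde M_N=M_N+O(\ell^{6/5})+o(1)$. The derivative of $\tilde M_N$ is a sum of $2k$ terms, each containing one commutator with $H$. We make three replacements in each term. Replacing the commutator by $\Pi B\Pi$, or by minus its adjoint for a starred factor, costs $O(\ell^{1/5})$. Replacing the other $\tilde a$ by $\Pi a\Pi$ then costs $O(\ell^{6/5}\ell^{-1})$. Removing the projections costs $o(1)$ by ($*$). Thus
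\begin{equation}\label{eq:approx}
M_N(t)-M_N(0)=-i\sum_{j=1}^k\int_0^t\big(M_{N,j}^+(s)-M_{N,j}^-(s)\big)ds+O(\ell^{1/5})+o(1).
\end{equation}
Here $M^+_{N,j}$ is \eqref{eq:moment} with $a_{h_j}$ replaced by $B_{h_j,\ell}$, and $M^-_{N,j}$ is \eqref{eq:moment} with $a^*_{f_j}$ replaced by $B^*_{f_j,\ell}$. The two are conjugate after exchanging $f$ and $h$, so we consider $M_{N,j}^+$.

In \eqref{eq:B}, only $O(N^{p-1})$ sets $A$ of size $p$ contain a variable on which $a_{h_1},\dots,a_{h_{j-1}}$ then act. They contribute $o(1)$. The other $\binom{N-k}{p}$ sets contribute equally. Hence the interaction part of $M_{N,j}^+$ is
\[
\sum_{p=1,2}\frac{b_p}{p!}\Tr O_p\gamma_N^{(k+p)}+o(1),\qquad O_p=J\,\cU_{p,\ell}(x_j-x_{k+1},\dots,x_j-x_{k+p}).
\]
The operator $O_p$ is bounded, and $O_p=O_p\eta$ for some $\eta\in C_c^\infty(\Lambda^{k+p})$. So $O_p\one(-\Delta\leq\lambda)$ is compact. The remaining part of $O_p$ contributes at most $C_\ell\lambda^{-1/2}$, both for $\gamma_N^{(k+p)}$ and for its limit, because their kinetic energies are bounded. Theorem \ref{thm:compact} now gives, uniformly in $s$,
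\[
M_{N,j}^+(s)\to\int\langle h_j,-\Delta\phi+\cN_\ell(\phi)\rangle\prod_{r\neq j}\langle h_r,\phi\rangle\prod_r\langle\phi,f_r\rangle\,d\mu_s(\phi),
\]
where
\[
\cN_\ell(\phi)(x)=\sum_{p=1,2}\frac{b_p}{p!}\,\phi(x)\int\cU_{p,\ell}(z_1,\dots,z_p)\prod_{r=1}^p|\phi(x-z_r)|^2\,dz .
\]
The functions $\cU_{p,\ell}$ form an approximate identity. By the H\"older and Sobolev inequalities, $\cN_\ell(\phi)$ is bounded in $L^{6/5}$ uniformly in $\ell$ and $\phi\in\mathbb B$. For each $\phi\in\mathbb B$ it tends to $\cN(\phi)$ in that space. Let $N\to\infty$ and then $\ell\to0$ in \eqref{eq:approx}. Dominated convergence gives \eqref{eq:liouville}.
\end{proof}

\section{Uniqueness for Large Solutions without Frequency Localization}\label{sec:unique}

We use the following known well-posedness statement for \eqref{eq:NLS} with $b_1,b_2\geq0$.

\medskip
\noindent(WP) \emph{There is a one-parameter group $\Phi_t$ of maps of $H^1(\Lambda)$ such that $t\mapsto\Phi_t\phi$ is a solution in $C(\R;H^1)$. It preserves the $L^2$ norm and commutes with phases. Every $\phi_*\in H^1$ has a neighborhood on which the maps $\Phi_t$, for small $|t|$, are uniformly Lipschitz in $H^1$.}
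\medskip

For the quintic equation, see \cite{CW,CKSTT} on $\R^3$, and \cite[Theorem 1.1]{HTT} and \cite{IP} on $\T^3$. For the cubic-quintic equation, see \cite{Zh,TVZ} on $\R^3$ and \cite[Theorems 1.1 and 1.2]{LYYZ} on $\T^3$. For the subcritical case $b_2=0$, see \cite{Bo,Tao}. In each case the Lipschitz bound comes from the contraction argument for local solutions.

\begin{theorem}\label{thm:unique}
If Borel probability measures $\mu_t$ on $\mathbb B$, $0\leq t\leq T$, satisfy \eqref{eq:liouville}, then $\mu_t=(\Phi_t)_\#\mu_0$.
\end{theorem}

We reduce this to the following statement about single trajectories.

\begin{proposition}\label{prop:weak}
Let $u:[0,T]\to H^1$ be bounded and weakly continuous, and suppose that $u(t)=u(0)+\int_0^t\cX(u(s))ds$ in $H^{-1}$. Then $u(t)=\Phi_tu(0)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
We use the superposition principle \cite[Theorem 7.1]{AT}, which says the following. Suppose that a weakly continuous curve of probability measures on $\R^{\mathbb N}$ solves the continuity equation against smooth cylinder functions, for a Borel vector field each of whose components is integrable in space and time. Then these measures are the time marginals of a probability measure on continuous paths, concentrated on integral curves of the field.

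The coordinates $\langle e_j,\phi\rangle$ identify $\mathbb B$, in its weak topology, with a compact subset of $\mathbb C^{\mathbb N}$. The components $\langle e_j,\cX(\phi)\rangle$ are bounded and continuous on it, by Rellich's theorem. We extend them by zero. Polynomials are dense in $C^1$ on compact sets, so \eqref{eq:liouville} extends to smooth cylinder functions, and the principle applies.

Almost every path lies in $\mathbb B$ at rational times, and hence at all times. It solves the equation tested against every $e_j$, and therefore in $H^{-1}$. By Proposition \ref{prop:weak}, it is an orbit of $\Phi_t$.
\end{proof}

\subsection{Stability in $H^{-1}$}

The flow is symplectic, so its Lipschitz bound in $H^1$ can be dualized.

\begin{lemma}\label{lem:dual}
Every $\phi_*\in H^1$ is the center of an $H^1$ ball on which, for small $|t|$,
\[
\|\Phi_t\phi-\Phi_t\phi'\|_{H^{-1}}\leq C_*\|\phi-\phi'\|_{H^{-1}} .
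\]
\end{lemma}

\begin{proof}
Let the maps $\Phi_t$ be $C_*$-Lipschitz in $H^1$ on the ball $B(\phi_*,2\rho)$. Choose a smaller concentric ball $B'$ and a shorter time interval on which $\Phi_tB'\subset B(\phi_*,\rho)$. Take $\phi,\phi'\in B'$ with $\delta=\|\phi-\phi'\|_{H^1}<\rho$, and take $e$ with $\|e\|_{H^1}=1$. For $s$ between $0$ and $t$ put
\[
u(s)=\Phi_s\phi,\qquad v(s)=\Phi_s\phi'-u(s),\qquad z(s)=\Phi_{s-t}(u(t)+\delta e)-u(s).
\]
Both $v$ and $z$ have $H^1$ norm at most $C_*\delta$. For the real pairing $(\cdot,\cdot)=\operatorname{Re}\langle\cdot,\cdot\rangle$, the equation gives
\[
\frac d{ds}(iz,v)=\big(\cN(u+z)-\cN(u),v\big)-\big(z,\cN(u+v)-\cN(u)\big).
\]
The derivative $\cN'(u)$ is a Hessian, so it is symmetric and the bilinear terms cancel. The rest is $O(\delta^3)$ by the Sobolev inequality. Hence
\[
\delta\,|(ie,v(t))|\leq C_*\delta\,\|v(0)\|_{H^{-1}}+C\delta^3 .
\]
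Taking the supremum over $e$ gives $\|v(t)\|_{H^{-1}}\leq C_*\|v(0)\|_{H^{-1}}+C\delta^2$. For arbitrary $\phi,\phi'\in B'$, divide the segment between them into $m$ equal parts and add these bounds. The total error is $O(1/m)$, and we let $m\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:weak}}

Suppose first that $u$ is strongly continuous in $H^1$ at a time $t_*$. Choose an interval $\mathcal I$ around $t_*$, open in $[0,T]$, so short that Lemma \ref{lem:dual} with $\phi_*=u(t_*)$ applies to all $\Phi_ru(s)$ with $s\in\mathcal I$ and $|r|\leq|\mathcal I|$. Fix $t\in\mathcal I$ and put $v(s)=\Phi_{t-s}u(s)$. For $s,s+r\in\mathcal I$,
\[
\|v(s+r)-v(s)\|_{H^{-1}}\leq C_*\|u(s+r)-\Phi_ru(s)\|_{H^{-1}} .
\]
The right side is $O(|r|)$ uniformly in $s$. It is $o(|r|)$ if $s$ is a Lebesgue point of $\cX(u(\cdot))$, because both curves then have derivative $\cX(u(s))$ at $r=0$. So $v$ is Lipschitz in $H^{-1}$ with zero derivative almost everywhere, and
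\begin{equation}\label{eq:orbit}
u(t)=\Phi_{t-s}u(s)
\end{equation}
for all $s,t\in\mathcal I$.

Let $\Sigma$ be the set of times at which $u$ is not strongly continuous. We have shown that $\Sigma$ is closed and that \eqref{eq:orbit} holds on each component of its complement. By weak continuity, \eqref{eq:orbit} also holds on the closure of each component.

Suppose that $\Sigma\neq\varnothing$. The function $\|u(t)\|_{H^1}$ is lower semicontinuous. By Baire's theorem, its restriction to $\Sigma$ is continuous at some $t_*\in\Sigma$. Then $u|_\Sigma$ is strongly continuous at $t_*$. Given $t_m\to t_*$ in $[0,T]$, let $s_m$ be a point of $\Sigma$ nearest to $t_m$. We have $s_m\to t_*$, and so by \eqref{eq:orbit} and (WP),
\[
u(t_m)=\Phi_{t_m-s_m}u(s_m)\to u(t_*)\quad\text{in }H^1 .
\]
This contradicts $t_*\in\Sigma$. Hence $\Sigma$ is empty, and \eqref{eq:orbit} holds on $[0,T]$. \qed

\section{Proof of the Main Theorems}\label{sec:proof}

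\subsection{Proof of Theorem \ref{thm:general}}

By complex conjugation it suffices to consider $t\in[0,T]$. For a unit vector $\phi$ and $P=|\phi\rangle\langle\phi|$, we have
\[
\Tr\big|\gamma_N^{(k)}-P^{\otimes k}\big|\leq2\big(1-\Tr P^{\otimes k}\gamma_N^{(k)}\big)^{1/2}\leq2\big(k(1-\Tr P\gamma_N^{(1)})\big)^{1/2}.
\]
So if \eqref{eq:chaos} fails, there are $\eta>0$, a subsequence and times $t_N\to t$ such that
\begin{equation}\label{eq:contra}
\langle\phi(t),\gamma_N^{(1)}(t_N)\phi(t)\rangle\leq1-\eta .
\end{equation}
Choose $E>C_0$ so large that $\delta=2(C_0/E)^{1/2}<\eta/4$. By (c), the normalized cutoff $\Pi_E\psi_N/\|\Pi_E\psi_N\|$ is within $\delta$ of $\psi_N$ at all times. Apply Theorems \ref{thm:compact}, \ref{thm:conv} and \ref{thm:unique} to the cutoff states. Along a further subsequence we obtain limit measures $\mu_t=(\Phi_t)_\#\mu_0$.

By (b), $\int|\langle\phi_0,\phi\rangle|^{2k}d\mu_0(\phi)\geq1-2\delta$ for every $k$. Letting $k\to\infty$, we see that $\mu_0$ gives mass at least $1-2\delta$ to the circle $\{e^{i\alpha}\phi_0\}$. Hence $\mu_t$ gives at least that mass to $\{e^{i\alpha}\phi(t)\}$. Returning to the original states,
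\[
\liminf_{N\to\infty}\langle\phi(t),\gamma_N^{(1)}(t_N)\phi(t)\rangle\geq1-4\delta
\]
along this subsequence. This contradicts \eqref{eq:contra}. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We take $V_{N,1}=0$ and check that $V_{N,2}=N^{6\beta-2}V(N^\beta\cdot)$ is short-range with coupling $b_0$. Rescaling \eqref{eq:b} gives
\[
N^2b(V_{N,2})=\inf_\sigma\Big\{N^{2-4\beta}\langle\sigma,L_2\sigma\rangle+\int V|1-\sigma|^2\Big\}.
\]
If $\beta<\frac12$, the choice $\sigma=0$ gives the upper bound $\int V$. Almost minimizers therefore tend to zero in $\dot H^1$, and Fatou's lemma shows that the limit is $\int V$. If $\beta\geq\frac12$, take $\sigma\in C_c^\infty$ with values in $[0,1]$, equal to one on a large ball. This shows that the infimum $b(V)$ is finite for $\beta=\frac12$. For $\beta>\frac12$ it bounds the upper limit by the integral of $V$ outside the ball, so the limit is zero.

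For $w=(y,z)$ let $d(w)$ be the diameter of $\{0,y,z\}$, and let $m=\log\log N$. Put
\[
V'=\min(V,m)\one(d\leq m)\ \text{ if }\beta<\tfrac12,\qquad V'=V\one(d\leq m)\ \text{ if }\beta\geq\tfrac12,
\]
and let $V'_{N,2}$ be the rescaling of $V'$. Condition (i) of Definition \ref{def:short} holds by dominated convergence. Condition (ii) holds with $R_N=2mN^{-\min(\beta,1/2)}$. For $\beta\geq\frac12$ the first alternative in (iii) holds. For $\beta<\frac12$ the second holds, because $V'_{N,2}\leq64m^7N^{-2}R_N^{-6}$. \qed

\appendix

\section{Unbounded Potentials and Hard Cores}\label{app}

We show that it suffices to prove Theorem \ref{thm:general} when each potential is bounded and compactly supported. Fix $N$. With $d(y)=|y|$ for $p=1$ and $d$ as above for $p=2$, put
\[
V^m_{N,p}=\min(V_{N,p},m)\one(d\leq m),
\]
and let $H_N^m$ be the corresponding Hamiltonian.

First, $b(V^m_{N,p})\uparrow b(V_{N,p})$ as $m\to\infty$. Indeed, the minimizers are bounded in $\dot H^1$. A subsequence converges weakly and almost everywhere. By lower semicontinuity and Fatou's lemma, the limit is a competitor for $b(V_{N,p})$ with energy at most $\lim_mb(V^m_{N,p})$.

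Second, the forms of $H_N^m$ increase to the form of $H_N$. Let $P_N$ be the projection onto the closure of the form domain of $H_N$. The monotone convergence theorem for closed forms that need not be densely defined \cite{Si} gives $f(H_N^m)\to f(H_N)P_N$ strongly, for every continuous $f$ vanishing at infinity. For compactly supported $f$, the functions $e^{-it\lambda}f(\lambda)$, $|t|\leq N$, form a compact set in the supremum norm. Vectors of the form $f(H_N)P_N\xi$ are dense in the range of $P_N$, which contains $\psi_N(0)$. Hence
\[
\lim_{m\to\infty}\sup_{|t|\leq N}\big\|e^{-itH_N^m}\psi_N(0)-e^{-itH_N}\psi_N(0)\big\|=0 .
\]

Choose $m=m(N)$ so that this supremum and $N^p|b(V_{N,p}^m)-b(V_{N,p})|$ are at most $1/N$. The truncated sequences are short-range with the same couplings, with $\min(V'_{N,p},V^m_{N,p})$ as their first part. Condition (c) persists because $H_N^m\leq H_N$. Finally, \eqref{eq:chaos} for $H_N^{m(N)}$ implies \eqref{eq:chaos} for $H_N$.

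\end{document}
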